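\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\Ric{\operatorname{Ric}}
\def\BRic{\operatorname{BRic}}
\def\Dil{\operatorname{Dil}_2}
\def\Vol{\operatorname{Vol}}
\def\Area{\operatorname{Area}}
\def\Div{\operatorname{div}}
\def\heat{\left(\frac{\partial}{\partial t}-\Delta\right)}
\def\R{\mathbb{R}}
\def\wt{\widetilde}
\def\wh{\widehat}

\begin{document}

\title{A Schwarz lemma for areas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every map from a closed $m$-manifold with sectional curvature at least $-1$ to a closed manifold with sectional curvature at most $-1$ is homotopic to a map which expands areas by a factor of at most $2m-3$. This is a Schwarz lemma for the two dimensional Jacobian, which the natural maps of Besson-Courtois-Gallot do not control. If the target is a surface, a lower bound on the bi-Ricci curvature suffices, and we obtain the sharp constant together with rigidity. As an application, we extend the sharp area bound for incompressible surfaces in three-manifolds to every codimension. The maps are minimal graphs, constructed by mean curvature flow while the target is gradually enlarged.
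\end{abstract}

\maketitle

\section{Introduction}

It is a general principle that negative curvature of the target limits how much a map has to expand. For holomorphic maps this is the Schwarz-Ahlfors lemma. Its counterpart for homotopy classes is the real Schwarz lemma of Besson-Courtois-Gallot \cite{BCG}. If $M$ is closed with volume entropy $\mathrm{ent}(M)$ and $N$ has sectional curvature at most $-1$, then every map $M\to N$ is homotopic to one whose $p$-dimensional Jacobians are at most $\left((\mathrm{ent}(M)+\varepsilon)/(p-1)\right)^p$, provided $p\ge3$. Nothing of this kind holds for $p=1$, as the iterates of a Dehn twist show. The remaining case $p=2$ concerns the $2$-dilation
$$\Dil(f)=\sup\{|df(u)\wedge df(w)|:\ u,w\ \text{orthonormal}\},$$
and here the estimate of \cite{BCG} breaks down. There are bounds on the level of homology, due to Gromov \cite{Gromov}, and pointwise bounds for harmonic maps whose dilatation is assumed to be bounded \cite{GIP}. For minimal maps between surfaces there is the Schwarz-Pick lemma of Savas-Halilaj \cite{SH}. To our knowledge, it has remained open for $\dim M\ge3$ whether every homotopy class contains a map whose $2$-dilation is bounded in terms of the dimension and a lower curvature bound of $M$ alone.

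Maps with $\Dil(f)<1$ are called area decreasing. Since the work of Tsui-Wang \cite{TW} they have been studied by the mean curvature flow of their graphs, see \cite{LL,SS,ASS,TTW}. Lee-Tam-Wan \cite{LTW} treated the borderline case $\Dil(f)\le 1$ in positive curvature. They showed by a strong maximum principle that such a map either becomes area decreasing at once or is rigid. In all these works a bound on $\Dil$ is the hypothesis. In the first part of this paper we use the idea of \cite{LTW} as the openness step of a continuity method, so that the bound becomes the conclusion. We need the following curvature of Shen-Ye \cite{ShenYe}.

\begin{defn}
Let $\{u_i\}_{i=1}^m$ be an orthonormal frame, and let $K_{ij}$ be the sectional curvature of the plane spanned by $u_i,u_j$. The bi-Ricci curvature is
$$\BRic(u_1,u_2)=\Ric(u_1,u_1)+\Ric(u_2,u_2)-K_{12}=K_{12}+\sum_{k=3}^m(K_{1k}+K_{2k}).$$
\end{defn}

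It is a sum of $2m-3$ sectional curvatures, and it equals half of the scalar curvature if $m=2,3$. All manifolds below are connected and of dimension at least two, and $K_M,K_N$ denote sectional curvatures.

\begin{thm}\label{t-1}
Let $(M^m,g)$ and $(N^n,h)$ be closed manifolds with $K_N\le-1$, and let $b>0$. Assume one of the following:
\begin{enumerate}
\item[(i)] $K_M\ge -b/(2m-3)$;
\item[(ii)] $\BRic_M\ge-b$ and $K_M\le b$;
\item[(iii)] $\BRic_M\ge-b$ and $n=2$.
\end{enumerate}
Then every continuous map from $M$ to $N$ is homotopic to a smooth map $f$ with
$$\Dil(f)\le b,$$
whose graph is a minimal submanifold of $(M\times N,g\oplus b^{-1}h)$.
\end{thm}

Thus $K_M\ge-1$ gives $\Dil(f)\le 2m-3$, which answers the question above. By (ii), if $K_M\le0$ then $\Ric_M\ge-b/2$ is enough. We do not know whether $2m-3$ is optimal for $m\ge3$, and we obtain no bound in terms of the entropy.

The theorem is also an existence result for minimal maps in the sense of Eells \cite{Eells} and Schoen \cite{Schoen}: if $K_M\ge-1$ and $K_N\le-(2m-3)$, then every homotopy class contains a smooth map with minimal graph. For $m\ge3$, the convergence theorems in the works cited above require $\Ric_M\ge0$, and their limits are totally geodesic.

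In case (iii) the constant is sharp in every dimension, and we can describe the extremal case.

\begin{thm}\label{t-2}
Let $(M^m,g)$ be a closed manifold with $\BRic_M\ge-1$, let $(N^2,h)$ be a closed surface with $K_N\le-1$, and let $f_0:M\to N$ be continuous. Then either $f_0$ is homotopic to an area decreasing map, or $K_N\equiv-1$ and the universal cover of $M$ is isometric to $\mathbb H^2\times X^{m-2}$ with $\Ric_X\ge0$.
\end{thm}

A more precise statement is Theorem \ref{t-rigid}. For $m=3$, the assumption on $M$ is just that its scalar curvature is at least $-2$.

The second part of the paper concerns incompressible surfaces. In a closed three-manifold with scalar curvature at least $-2b$, the stability argument of Schoen-Yau \cite{SY} gives $b\cdot\Area(\Sigma)\ge2\pi|\chi(\Sigma)|$ for two-sided incompressible surfaces of negative Euler characteristic, see also \cite{ShenZhu,Nunes}. That argument depends on the surface having codimension one. Using Theorem \ref{t-1} in its place, we remove this restriction.

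\begin{thm}\label{t-3}
Let $(M^m,g)$ be a closed manifold with $\BRic_M\ge-b$, where $b\ge0$. Let $\Sigma$ be a closed surface with $\chi(\Sigma)<0$, and let $\iota:\Sigma\to M$ be a smooth map which is injective on fundamental groups. Then
$$b\cdot\Area(\iota)\ge2\pi|\chi(\Sigma)|.$$
\end{thm}

Equality holds for a slice of the product of a hyperbolic surface and a flat torus. Taking $b=0$, we see that in any dimension the fundamental group of a closed manifold with $\BRic\ge0$ contains no hyperbolic surface group. For other topological restrictions coming from bi-Ricci curvature, in low dimensions, see \cite{BHJ,Xu,Ma}.

Let us describe the proof of Theorem \ref{t-1}. Shrinking $N$ makes a given map area decreasing and makes $K_N$ more negative. This was used by Assimos, Savas-Halilaj and Smoczyk \cite{ASS}, who also discovered that bi-Ricci curvature governs the area decreasing condition when $n=2$. Our task is to enlarge $N$ again. At each scale we flow the map to a minimal one. By the maximum principle the limit is strictly area decreasing, so there is room to increase the scale. To continue up to the critical scale, we need a gradient estimate which depends neither on time nor on the gap $1-\Dil(f)$. We derive it from a bound on the volume of the graph.

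Section \ref{s-prelim} contains the estimates for area non-increasing graphs. Section \ref{s-main} has four parts: the maximum principle, the continuity argument, rigidity, and the application to incompressible surfaces.

\section{Preliminaries: graphical mean curvature flow and uniform estimates}\label{s-prelim}

In this section $(M^m,g)$ and $(N^n,h)$ are closed and $K_N\le0$. No assumption is made on the curvature of $M$. Fix $r_0\in(0,1)$. For $r\in[r_0,1]$ we give $M\times N$ the metric
$$G_r=g\oplus rh.$$
Lengths and curvatures on $N$, and the terms area decreasing and area non-increasing, will refer to $rh$. The symbols $\Dil$ and $K_N$ always refer to $h$. Thus $f$ is area non-increasing at scale $r$ if $r\Dil(f)\le1$. The constants $c,C,C_i>0$ may depend on $(M,g)$, $(N,h)$ and $r_0$, but not on $r$.

\subsection{The flow and the monotonicity formula}

A graphical mean curvature flow is a family of embeddings $F_t:M\to(M\times N,G_r)$ with $\partial_tF=H$, such that $\Gamma_t=F_t(M)$ is the graph of a smooth map $f_t:M\to N$. Any smooth $f_0$ generates such a flow for a short time. We regard a minimal graph as a stationary flow. We write $A$ for the second fundamental form, and $\nabla,\Delta$ for the operators of the induced metric. The volume element satisfies $\partial_t\,d\mu=-|H|^2d\mu$.

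Embed $M$ and $N$ isometrically in Euclidean spaces and dilate the second one by $\sqrt r$. This realizes $(M\times N,G_r)$ in some $\R^Q$, with second fundamental form bounded independently of $r$. Hence the Euclidean mean curvature vector $\wt H$ of $\Gamma_t$ satisfies $|H-\wt H|\le C_0$. For $p\in\Gamma_{t_0}$ and $t<t_0$ let
$$\rho=\left(4\pi(t_0-t)\right)^{-m/2}\exp\left(-\frac{|F-p|^2}{4(t_0-t)}\right),\qquad Z=-\frac{(F-p)^\perp}{2(t_0-t)}.$$
For a $C^2$ function $\psi$, Huisken's monotonicity formula \cite{Huisken}, in the form used in \cite{Wang02}, reads
\begin{equation}\label{e-huisken}
\frac d{dt}\int_{\Gamma_t}\psi\rho=\int_{\Gamma_t}\rho\heat\psi-\int_{\Gamma_t}\psi\rho\,\langle Z-H,Z-\wt H\rangle.
\end{equation}
The last inner product is at least $-C_0^2/4$, and $\int\psi\rho\to\psi(p,t_0)$ as $t\to t_0$. So if $\psi\ge0$ and $(\partial_t-\Delta)\psi\le0$ on $[t_0-\tau,t_0]$, where $\tau\le1$, then
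\begin{equation}\label{e-mean}
\psi(p,t_0)\le C\tau^{-m/2}\int_{\Gamma_{t_0-\tau}}\psi.
\end{equation}

\subsection{Geometry of area non-increasing graphs}

Let $\lambda_1\ge\lambda_2\ge\cdots\ge0$ be the singular values of $df$ at a point, with $\lambda_i=0$ for $i>\min\{m,n\}$. Choose orthonormal frames $\{u_i\}_{i=1}^m$ of $(M,g)$ and $\{v_a\}_{a=1}^n$ of $(N,rh)$ with $df(u_i)=\lambda_iv_i$. Then
$$e_i=\frac{u_i+\lambda_iv_i}{\sqrt{1+\lambda_i^2}},\qquad \nu_a=\frac{v_a-\lambda_au_a}{\sqrt{1+\lambda_a^2}}$$
are orthonormal tangent and normal frames of the graph. Put $A^a_{ij}=\langle A(e_i,e_j),\nu_a\rangle$ and
$$\sigma_i=\frac{\lambda_i^2}{1+\lambda_i^2},\qquad R_i=\sum_{k\ne i}\left((1-\sigma_k)K^M_{ik}-\sigma_kK^N_{ik}\right).$$
Here $K^M_{ik}$ and $K^N_{ik}$ are the sectional curvatures of $g$ on $u_i\wedge u_k$ and of $rh$ on $v_i\wedge v_k$. Components with an index out of range are zero. Note that $|R_i|\le C$.

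We measure the slope of the graph by the smooth function
$$\phi=\frac12\sum_i\log(1+\lambda_i^2)\ge0.$$
By Wang \cite{Wang02} (see also \cite{TW,LL}), we have $\nabla_k\phi=\sum_i\lambda_iA^i_{ik}$, and along the flow
\begin{equation}\label{e-phi}
\heat\phi=-|A|^2-\sum_{i,k}\lambda_i^2(A^i_{ik})^2-\sum_k\sum_{i\ne j}\lambda_i\lambda_jA^i_{jk}A^j_{ik}-\sum_i\sigma_iR_i.
\end{equation}
The right side remains coercive when $\lambda_1\lambda_2=1$. Inequalities of this type are familiar from Bernstein theorems, see \cite{JXY,DJX}.

\begin{lma}\label{l-phi}
At points where $\lambda_1\lambda_2\le1$,
\begin{equation}\label{e-phi2}
\heat\phi\le-\frac14|A|^2-\frac1m|\nabla\phi|^2+C_1.
\end{equation}
For graphs in $\R^m\times\R^n$ this holds with $C_1=0$.
\end{lma}

\begin{proof}
By Cauchy-Schwarz, $\sum_{i,k}\lambda_i^2(A^i_{ik})^2\ge|\nabla\phi|^2/m$. We split
$$|A|^2+\sum_k\sum_{i\ne j}\lambda_i\lambda_jA^i_{jk}A^j_{ik}$$
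according to the unordered triple of indices which occurs. A triple $(i,i,i)$ carries no cross term. For $(i,j,j)$ with $i\ne j$, put $x=A^i_{jj}$ and $y=A^j_{ij}$. The contribution is
$$x^2+2y^2+2\lambda_i\lambda_jxy\ge\left(1-\tfrac1{\sqrt2}\right)(x^2+2y^2).$$
For distinct $i,j,k$, put $x=A^i_{jk}$, $y=A^j_{ik}$ and $z=A^k_{ij}$. The contribution is
$$2(x^2+y^2+z^2)+2(\lambda_i\lambda_jxy+\lambda_j\lambda_kyz+\lambda_i\lambda_kxz).$$
One of $xy,yz,xz$ is non-negative, say $yz$. So the cross terms are at least $-2|x|(|y|+|z|)\ge-\sqrt2(x^2+y^2+z^2)$. The total is therefore at least $(1-1/\sqrt2)|A|^2\ge|A|^2/4$.
\end{proof}

\subsection{Curvature estimates}

The next lemma is a uniform version of the regularity argument in \cite{Wang02}.

\begin{lma}\label{l-curv}
Given $L,\tau>0$ and $k\ge1$, there is $C=C(L,\tau,k)$ with the following property. If a graphical mean curvature flow on $[0,\tau]$ satisfies $\lambda_1\le L$ and $\lambda_1\lambda_2\le1$, then $\|df_\tau\|_{C^k}\le C$.
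\end{lma}

\begin{proof}
By the standard interior estimates for the derivatives of $A$, it suffices to bound $t|A|^2$. Suppose there is a sequence of such flows for which $\Lambda_j=\max t|A|^2\to\infty$. Rescale the $j$-th flow parabolically about a point where the maximum is attained, so that $|A|=1$ there. The rescaled flows have $|A|^2\le2$ on $[-\Lambda_j/2,0]$, and their singular values are unchanged. A subsequence converges smoothly to a flow $\Gamma_t$, $t\le0$, of entire graphs in $\R^m\times\R^n$ with
$$\lambda_1\le L,\quad\lambda_1\lambda_2\le1,\quad|A|^2\le2,\quad0\in\Gamma_0,\quad|A|(0,0)=1.$$

Let $\rho$ be centered at $(0,0)$. Since the slope and curvature are bounded, \eqref{e-huisken} holds on $\Gamma_t$ with $\wt H=H$, see \cite{EH}. The function $\theta(t)=\int_{\Gamma_t}\rho$ is non-increasing, is at most $(1+L^2)^{m/2}$, and tends to $1$ as $t\to0$. Taking $\psi=\phi$, which is bounded, and using Lemma \ref{l-phi}, we get
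$$\int_{-\infty}^0\int_{\Gamma_t}|A|^2\rho\,dt<\infty.$$
Hence $|t_j|\int_{\Gamma_{t_j}}|A|^2\rho\to0$ for some $t_j\to-\infty$.

Write $|t_j|^{-1/2}\Gamma_{t_j}$ as the graph of an $L$-Lipschitz map $w_j$. Its Gaussian area is $\theta(t_j)\ge1$, so $w_j(0)$ stays bounded. Since $|D^2w_j|\le C(L)|A|$ on this graph, $D^2w_j\to0$ in $L^2_{loc}$. After passing to a subsequence, $w_j$ converges locally uniformly to an affine map, and $Dw_j$ converges almost everywhere. By dominated convergence, $\theta(t_j)$ tends to the Gaussian area of an affine plane, which is at most $1$.

Thus $\theta\equiv1$, and \eqref{e-huisken} shows that $\Gamma_t=\sqrt{-t}\,\Gamma_{-1}$. As $|A|$ stays bounded when $t\to0$, we get $A\equiv0$. This contradicts $|A|(0,0)=1$.
\end{proof}

\subsection{A gradient estimate independent of time}

The maximum principle applied to \eqref{e-phi2} allows $\phi$ to grow linearly in time. We rule this out by a parabolic form of the integral method of Bombieri-De Giorgi-Miranda \cite{BDM}, which was adapted to area decreasing minimal graphs in Euclidean space by Wang \cite{Wang04}.

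\begin{thm}\label{t-grad}
For every $V>0$ there is $L>0$ with the following property. Let $r\in[r_0,1]$, and let $\Gamma_t$, $t\in[0,\infty)$, be a graphical mean curvature flow in $(M\times N,G_r)$ with $\lambda_1\lambda_2\le1$ and $\Vol(\Gamma_0)\le V$. Then $\lambda_1\le L$ on $\Gamma_t$ for all sufficiently large $t$.
\end{thm}

\begin{proof}
In this proof constants may also depend on $V$. Note that $\Vol(\Gamma_t)\le V$ for all $t$. Choose $\delta\in(0,1)$, independent of $r$, such that $4\delta$ is less than the injectivity radii of $(M,g)$ and $(N,rh)$. We also require that points of $M\times N$ at Euclidean distance less than $\delta$ are at $G_r$-distance less than $2\delta$.

\begin{claim}\label{c-osc}
Let $t_0\ge1$, let $B\subset M$ be a ball of radius $\delta$, and let $\wt f_{t_0}:B\to\wt N$ be a lift of $f_{t_0}$ to the universal cover. Then $\wt f_{t_0}(B)$ has diameter at most $C$.
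\end{claim}

We assume the claim for the moment. Fix a partition of unity $\{\chi_\alpha\}$ subordinate to a finite cover of $M$ by balls $B_\alpha$ of radius $\delta$. Given $t\ge1$, lift $f_t$ on each $B_\alpha$, choose a point $y_\alpha$ in the image of the lift, and let $q_\alpha=\frac12d^2(\cdot,y_\alpha)$ on $\wt N$. Since $K_N\le0$, the function $q_\alpha$ is smooth and its Hessian satisfies $D^2q_\alpha(v,v)\ge|v|^2$. Evaluating the gradients $Dq_\alpha$ along the lifts, we obtain a vector field
$$Y=\sum_\alpha\chi_\alpha Dq_\alpha$$
along $\Gamma_t$, tangent to the factor $N$. By the claim, $|Dq_\alpha|\le C$ at the points concerned. Hence $|Y|\le C$ and
\begin{equation*}
\begin{split}
\Div_{\Gamma_t}Y&=\sum_{\alpha,i}\left(\chi_\alpha\sigma_iD^2q_\alpha(v_i,v_i)+\frac{\lambda_i}{1+\lambda_i^2}\,d\chi_\alpha(u_i)\langle Dq_\alpha,v_i\rangle\right)\\
&\ge\sigma_1-C\sum_i\frac{\lambda_i}{1+\lambda_i^2}.
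\end{split}
\end{equation*}
The right side is always at least $-C$. If $\lambda_1\ge1$, it is at least $\frac12-Cm/\lambda_1$, because $\lambda_i\le1/\lambda_1$ for $i\ge2$. So at each point either $\Div_{\Gamma_t}Y\ge\frac14$ or $\phi\le C$. In both cases
$$\phi\,\Div_{\Gamma_t}Y\ge\tfrac14\phi-C.$$
The divergence theorem gives $\int\phi\,\Div_{\Gamma_t}Y=-\int\langle\nabla\phi+\phi H,Y\rangle$. Thus $I(t)=\int_{\Gamma_t}\phi$ satisfies
$$I\le C\left(1+\int_{\Gamma_t}|\nabla\phi|+\int_{\Gamma_t}\phi|H|\right).$$
By Young's inequality, after absorbing $I/2$ on the left,
\begin{equation}\label{e-poincare}
I\le C_2\left(1+\frac1m\int_{\Gamma_t}|\nabla\phi|^2+\int_{\Gamma_t}\phi|H|^2\right).
\end{equation}
On the other hand, integrating \eqref{e-phi2} and then using \eqref{e-poincare}, we find for $t\ge1$
$$\frac{dI}{dt}\le-\frac1m\int_{\Gamma_t}|\nabla\phi|^2-\int_{\Gamma_t}\phi|H|^2+C_1V\le-\frac I{C_2}+1+C_1V.$$
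Hence $\limsup_{t\to\infty}I(t)\le C_2(1+C_1V)$. Finally we apply \eqref{e-mean} with $\tau=1$ to $\psi=\phi+C_1(t_0-t)$, and obtain
$$\max_{\Gamma_{t_0}}\phi\le C\left(I(t_0-1)+C_1V\right).$$
This gives the theorem.

We now prove Claim \ref{c-osc}. Let $C_3=2m+2C_0$ and $\tau=\delta^2/(2C_3)$. For $x\in B$ let $p=(x,f_{t_0}(x))$, and define on $M\times[t_0-\tau,t_0]$
$$\xi=\left(1-\frac{|F-p|^2+C_3(t-t_0+\tau)}{\delta^2}\right)_+^3.$$
Where $|F-p|\le1$ we have
$$\heat|F-p|^2=-2m+2\langle H-\wt H,F-p\rangle\ge-C_3,$$
so $\xi$ is a subsolution of the heat equation. Moreover $0\le\xi\le1$ and $\xi(p,t_0)=1/8$. Let $U_x$ be the component of $\{\xi>0\}$ in space-time which contains $(p,t_0)$. The function equal to $\xi$ on $U_x$ and to zero elsewhere is still a $C^2$ subsolution. By \eqref{e-mean}, the slice of $U_x$ at time $t_0-\tau$ has volume at least $c>0$.

Let $B'$ be the ball concentric with $B$ of radius $3\delta$. Extend $\wt f_{t_0}$ to a lift $\wt f_t$ of $f_t$ on $B'\times[t_0-\tau,t_0]$. The image $F(U_x)$ lies in the product of $B'$ with the ball of radius $2\delta$ about $f_{t_0}(x)$. This last ball is evenly covered and $U_x$ is connected. So on $U_x$ the map $\wt f_t\circ\pi_M\circ F_t$ stays in the open ball of radius $2\delta$ about $\wt f_{t_0}(x)$. Consequently $U_x$ and $U_{x'}$ are disjoint whenever $d(\wt f_{t_0}(x),\wt f_{t_0}(x'))\ge4\delta$. It follows that a $4\delta$-separated subset of $\wt f_{t_0}(B)$ has at most $V/c$ points. Since $\wt f_{t_0}(B)$ is connected, the claim follows.
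\end{proof}

Applying Theorem \ref{t-grad} and Lemma \ref{l-curv} to stationary flows, we get a compactness statement.

\begin{cor}\label{c-compact}
Let $r_j\in[r_0,1]$. Let $f_j:M\to N$ be smooth maps with $r_j\Dil(f_j)\le1$, whose graphs are minimal for $G_{r_j}$ and have uniformly bounded volume. Then a subsequence of $f_j$ converges in $C^\infty$.
\end{cor}

\section{Proof of the main theorems}\label{s-main}

From now on $K_N\le-1$, so that $K^N_{ik}\le-1/r$. Replacing $g$ by $bg$, we may assume $b=1$ in Theorem \ref{t-1}. Its three cases become:

\medskip
({\bf A}): $K_M\ge-1/(2m-3)$;

({\bf B}): $\BRic_M\ge-1$ and $K_M\le1$;

({\bf C}): $\BRic_M\ge-1$ and $n=2$.

\subsection{Evolution equations and the maximum principle}

Following \cite{TW}, let $S$ be the restriction to the graph of the tensor $\pi_M^*g-\pi_N^*(rh)$. It is diagonal in the frame $\{e_i\}$, with eigenvalues $S_1\le S_2\le\cdots$, where $S_i=1-2\sigma_i$. Since
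\begin{equation}\label{e-theta}
\Theta:=S_1+S_2=\frac{2(1-\lambda_1^2\lambda_2^2)}{(1+\lambda_1^2)(1+\lambda_2^2)},
\end{equation}
a map is area non-increasing exactly when the trace of $S$ on every $2$-plane is non-negative. Put $P_i=2\lambda_i/(1+\lambda_i^2)$. We use the following computation from \cite[Lemma 3.1 and the proof of Lemma 3.2]{LTW}, which goes back to \cite{TW}.

\begin{lma}\label{l-S}
Along a graphical mean curvature flow, the frame $\{e_i\}$ at a point extends to a local orthonormal tangent frame $\{E_i\}$ in space-time such that, at that point,
\begin{align*}
\nabla_l\left(S(E_i,E_i)\right)&=-2P_iA^i_{il},\\
\heat S(E_i,E_i)&=2\sum_{a=1}^n\sum_{l=1}^m(S_i+S_a)(A^a_{il})^2+P_i^2R_i.
\end{align*}
\end{lma}

Under our assumptions $R_1$ and $R_2$ have no sign. However, their sum has one where $\Theta=0$.

\begin{lma}\label{l-R}
Assume ({\bf A}), ({\bf B}) or ({\bf C}), and let $r\le1$. If $\lambda_1\lambda_2=1$ at a point, then $R_1+R_2\ge r^{-1}-1$ there.
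\end{lma}

\begin{proof}
We have $\sigma_1+\sigma_2=1$. Let $\sigma=\sum_{k\ge3}\sigma_k$. Then
$$R_1+R_2\ge\mathcal B+\frac{1+2\sigma}r,\qquad\text{where}\quad\mathcal B=K^M_{12}+\sum_{k=3}^m(1-\sigma_k)(K^M_{1k}+K^M_{2k}).$$
It suffices to show that $\mathcal B\ge-1-2\sigma$. Under ({\bf A}), $\mathcal B$ is a combination of $2m-3$ sectional curvatures with weights in $[0,1]$, so $\mathcal B\ge-1$. In the other two cases we write
$$\mathcal B=\BRic(u_1,u_2)-\sum_{k=3}^m\sigma_k(K^M_{1k}+K^M_{2k}).$$
The last sum is at most $2\sigma$ under ({\bf B}), and it vanishes under ({\bf C}).
\end{proof}

\begin{lma}\label{l-strict}
Assume ({\bf A}), ({\bf B}) or ({\bf C}), and let $r<1$. If a graphical mean curvature flow is area non-increasing on $[0,t_0]$ with $t_0>0$, then $f_{t_0}$ is area decreasing. In particular, an area non-increasing map with minimal graph is area decreasing.
\end{lma}

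\begin{proof}
Suppose $\lambda_1\lambda_2=1$ at $(x_0,t_0)$. The function $\vartheta=S(E_1,E_1)+S(E_2,E_2)$ is non-negative for $t\le t_0$ and vanishes at $(x_0,t_0)$. So $\nabla\vartheta=0$ and $(\partial_t-\Delta)\vartheta\le0$ there.

At this point $S_1=-S_2$ and $P_1=P_2>0$. Hence $\nabla\vartheta=0$ gives $A^1_{1l}=-A^2_{2l}$, and
$$S_1(A^1_{1l})^2+S_2(A^2_{2l})^2=0$$
for each $l$. The other quadratic terms in Lemma \ref{l-S} are non-negative, because $S_i+S_a\ge0$ for $a\ne i$. By Lemma \ref{l-R},
$$\heat\vartheta\ge P_1^2(R_1+R_2)\ge P_1^2(r^{-1}-1)>0,$$
which is a contradiction.
\end{proof}

\subsection{Enlarging the target}

Let $\Vol_r(f)$ denote the volume of the graph of $f$ with respect to $G_r$. We first work at a fixed scale.

\begin{lma}\label{l-flow}
Assume ({\bf A}), ({\bf B}) or ({\bf C}), and let $r\in[r_0,1)$. Every smooth map $f_0$ with $r\Dil(f_0)<1$ is homotopic to a smooth map $f$ such that the graph of $f$ is minimal for $G_r$, $r\Dil(f)\le1$ and $\Vol_r(f)\le\Vol_r(f_0)$.
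\end{lma}

\begin{proof}
Let $[0,T)$ be the largest interval on which the flow starting from $f_0$ exists and consists of graphs of area decreasing maps. Suppose $T<\infty$. By \eqref{e-phi2} and the maximum principle, $\phi\le\max_{\Gamma_0}\phi+C_1T$. By Lemma \ref{l-curv}, all derivatives of $f_t$ stay bounded as $t\to T$. So the flow extends as a graphical flow beyond $T$. By Lemma \ref{l-strict}, $f_T$ is area decreasing, which contradicts the choice of $T$. Hence $T=\infty$.

By Theorem \ref{t-grad} and Lemma \ref{l-curv}, all derivatives of $f_t$ stay bounded as $t\to\infty$. Since $\int_0^\infty\int_{\Gamma_t}|H|^2\,dt\le\Vol(\Gamma_0)$, there are $t_j\to\infty$ such that $\int_{\Gamma_{t_j}}|H|^2\to0$ and $f_{t_j}$ converges smoothly. The limit has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-1}]
Let $f_0$ be a smooth map in the given homotopy class. Choose $r_0\in(0,1)$ with $r_0\Dil(f_0)<1$, and let $V=r_0^{-m/2}\Vol_{r_0}(f_0)$. Let $\mathcal I$ be the set of $r\in[r_0,1]$ for which there is a smooth map $f$ homotopic to $f_0$ such that
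\begin{equation}\label{e-I}
\text{the graph of $f$ is minimal for $G_r$},\quad r\Dil(f)\le1,\quad\Vol_r(f)\le r^{m/2}V.
\end{equation}
By Lemma \ref{l-flow}, $r_0\in\mathcal I$. By Corollary \ref{c-compact}, $\mathcal I$ is closed. Let $r=\max\mathcal I$, and let $f$ satisfy \eqref{e-I}.

Suppose $r<1$. By Lemma \ref{l-strict} we have $r\Dil(f)<1$, so $r'\Dil(f)<1$ for some $r'\in(r,1)$. Since $G_{r'}\le(r'/r)G_r$,
$$\Vol_{r'}(f)\le(r'/r)^{m/2}\Vol_r(f)\le(r')^{m/2}V.$$
Applying Lemma \ref{l-flow} to $f$ at scale $r'$, we get $r'\in\mathcal I$, a contradiction. Therefore $1\in\mathcal I$, which is the assertion.
\end{proof}

\subsection{Rigidity for maps to surfaces}

At the critical scale $r=1$, Lemma \ref{l-R} no longer gives a strict inequality. As in \cite{LTW}, we then use the strong maximum principle. Together with Theorem \ref{t-1}, the next result proves Theorem \ref{t-2}.

\begin{thm}\label{t-rigid}
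Assume ({\bf C}). Let $f:M\to N$ be a smooth map with $\Dil(f)=1$ whose graph is minimal for $g\oplus h$. Then $K_N\equiv-1$, and the universal cover of $M$ is isometric to $\mathbb H^2\times X$ with $\Ric_X\ge0$. Moreover, $f$ is a submersion whose fibers are tangent to $X$, and $f$ preserves the area element of the factor $\mathbb H^2$.
\end{thm}

\begin{proof}
Since $n=2$, we have $S_i=1$ and $P_i=0$ for $i\ge3$. So $\Theta=\operatorname{tr}S-(m-2)$ is a smooth function. It is non-negative and vanishes somewhere. Summing the formulas of Lemma \ref{l-S} over all $i$, we get
$$\nabla_l\Theta=-2(P_1A^1_{1l}+P_2A^2_{2l})$$
and
\begin{equation}\label{e-lap}
\begin{split}
-\Delta\Theta={}&4\sum_l\left(S_1(A^1_{1l})^2+S_2(A^2_{2l})^2\right)+2\Theta\sum_l\left((A^2_{1l})^2+(A^1_{2l})^2\right)\\
&+\mathcal A+P_1^2R_1+P_2^2R_2,
\end{split}
\end{equation}
where
$$\mathcal A=2\sum_{a=1}^2\sum_{i=3}^m\sum_{l=1}^m(1+S_a)(A^a_{il})^2\ge0.$$

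We work on the open set $\{\Theta<1\}$ and allow constants to depend on $f$. On this set $S_1<\frac12$, so $\lambda_1^2>\frac13$ and $P_1\ge c$. By \eqref{e-theta},
$$0\le P_1-P_2=\frac{2(\lambda_1-\lambda_2)(1-\lambda_1\lambda_2)}{(1+\lambda_1^2)(1+\lambda_2^2)}\le C\Theta.$$
It follows that $|A^1_{1l}+A^2_{2l}|\le C(\Theta+|\nabla\Theta|)$, and hence
\begin{equation*}
\begin{split}
S_1(A^1_{1l})^2+S_2(A^2_{2l})^2&=S_1\left((A^1_{1l})^2-(A^2_{2l})^2\right)+\Theta(A^2_{2l})^2\\
&\ge-C(\Theta+|\nabla\Theta|).
\end{split}
\end{equation*}
Since $\sigma_1+\sigma_2=1-\Theta/2$, we also have
$$P_1^2R_1+P_2^2R_2\ge P_1^2\left(\BRic(u_1,u_2)-K^N_{12}\right)-C\Theta.$$
Inserting these estimates in \eqref{e-lap} gives
\begin{equation}\label{e-smp}
\Delta\Theta+\mathcal A+P_1^2\left(\BRic(u_1,u_2)-K^N_{12}\right)\le C(\Theta+|\nabla\Theta|).
\end{equation}
The second and third terms on the left are non-negative. By the strong maximum principle the zero set of $\Theta$ is open, so $\Theta\equiv0$. Thus $\lambda_1\lambda_2\equiv1$, and $f$ is a submersion onto $N$. Now \eqref{e-smp} shows that
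$$A(e_i,\cdot)=0\ \text{ for }i\ge3,\qquad\BRic(u_1,u_2)=K^N_{12}=-1.$$
In particular $K_N\equiv-1$.

Let $W$ be a local section of $\ker df$, and let $u\in TM$. The field $(W,0)$ is tangent to the graph and lies in the span of $e_3,\dots,e_m$. Its ambient derivative in the direction $(u,df(u))$ is $(\nabla^g_uW,0)$, and we have just seen that this has no normal component. Hence $\nabla^g_uW\in\ker df$. So $\ker df$ is parallel, and by the de Rham theorem $\wt M$ is the product of a surface and a manifold $X$ tangent to $\ker df$. The Gauss curvature of the surface equals $\BRic(u_1,u_2)=-1$, so it is $\mathbb H^2$. Finally, for a unit vector $w$ tangent to $X$,
$$-1\le\BRic(u_1,w)=-1+\Ric_X(w,w).$$
This completes the proof.
\end{proof}

\begin{rem}
Let $M$ be the product of a closed hyperbolic surface $N$ and a flat torus. If the projection of a $2$-plane to $TN$ has singular values $\alpha,\beta\in[0,1]$, then the bi-Ricci curvature of that plane is $(1-\alpha^2)(1-\beta^2)-1\ge-1$. A map homotopic to the projection $M\to N$ sends each slice $N\times\{x\}$ onto $N$, so its $2$-dilation is at least $1$. Also, each slice has area $2\pi|\chi(N)|$. Hence Theorem \ref{t-1}(iii) and Theorem \ref{t-3} are sharp for every $m$.
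\end{rem}

\subsection{Incompressible surfaces}

A surface as in Theorem \ref{t-3} need not be a homotopy retract of $M$. It is one of a covering space, but that space may be noncompact. We therefore close up a large piece of the covering space, with an arbitrarily small loss of curvature.

\begin{lma}\label{l-close}
Let $(\wh M,g)$ be a Riemannian covering of a closed manifold with $\BRic\ge-1$. Let $E\subset\wh M$ be compact and connected, and let $\varepsilon>0$. Then there are a closed manifold $(M',g')$, an embedding of a neighborhood of $E$ into $M'$, and a continuous map $\pi:M'\to\wh M$ restricting to the identity on $E$, such that
$$\BRic_{g'}\ge-(1+\varepsilon)\ \text{ on }M',\qquad g'\le(1+\varepsilon)g\ \text{ on }E.$$
\end{lma}

\begin{proof}
We may assume that $\wh M$ is noncompact. Take a finite partition of unity on the base subordinate to evenly covered balls, and let $\{\chi_j\}$ be the lifted partition. Fix $o\in\wh M$ and points $x_j$ in the support of $\chi_j$. The function $\psi=\sum_j d(o,x_j)\chi_j$ is smooth, non-negative and proper. Since $\sum_j\chi_j=1$, and $|d(o,x_j)-d(o,\cdot)|$ is uniformly bounded on the support of $\chi_j$, there is $\Lambda$ with $|\nabla\psi|,|\nabla^2\psi|\le\Lambda$.

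Let $w=1-\delta\psi$, where $\delta>0$ is so small that
$$w\ge(1+\varepsilon)^{-1/2}\ \text{ on }E,\qquad(2m-3)(2\delta\Lambda+\delta^2\Lambda^2)\le\varepsilon.$$
Choose a regular value $a<0$ of $w$, and let $\Omega$ be the component of $\{w\ge a\}$ containing $E$. Let $M'$ be the double of $\Omega$, and let $\pi:M'\to\Omega$ be the folding map. The set $\Omega_0=\Omega\cap\{w\ge0\}$ is compact and lies in the interior of $\Omega\subset M'$. So we can fix a smooth metric $g_1$ on $M'$ which equals $g$ near $\Omega_0$.

For $0<c<\frac12$, choose a smooth convex function $\zeta$ with $\zeta(s)=c$ for $s\le0$ and $\zeta(s)=s$ for $s\ge2c$. Then $0\le\zeta'\le1$ and $\zeta(s)\ge s$. Define $u=\zeta(w)$ on $\Omega$ and $u=c$ on the rest of $M'$. This is a smooth function with $c\le u\le1$. Let
$$g'=u^{-2}g_1.$$
Since $u\ge w$, we have $g'\le(1+\varepsilon)g$ on $E$. In a $g_1$-orthonormal frame, the sectional curvatures are related by
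$$K^{g'}_{ij}=u^2K^{g_1}_{ij}+u(\nabla^2_{ii}u+\nabla^2_{jj}u)-|\nabla u|^2.$$
On $\Omega_0$ we have $|\nabla u|\le\delta\Lambda$. Because $\zeta$ is convex, we also have
$$\nabla^2u=\zeta'\nabla^2w+\zeta''dw\otimes dw\ge-\delta\Lambda g.$$
Summing over the $2m-3$ planes in the definition of $\BRic$, we get $\BRic_{g'}\ge-1-\varepsilon$ on $\Omega_0$, for every $c$. Outside $\Omega_0$ we have $g'=c^{-2}g_1$. As $g_1$ does not depend on $c$, it follows that $\BRic_{g'}\ge-1$ there if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-3}]
It suffices to treat $b>0$, since the case $b=0$ follows by letting $b\to0$. By scaling we may assume $b=1$. Give $\Sigma$ a hyperbolic metric $h$. Let $\wh M$ be the covering of $M$ with fundamental group $\iota_*\pi_1(\Sigma)$, and let $\hat\iota:\Sigma\to\wh M$ be the lift of $\iota$. Then $\hat\iota$ is an isomorphism on fundamental groups. Since $\Sigma$ is aspherical, there is a continuous map $q:\wh M\to\Sigma$ such that $q\circ\hat\iota$ is homotopic to the identity.

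Apply Lemma \ref{l-close} with $E=\hat\iota(\Sigma)$. By Theorem \ref{t-1}(iii), the map $q\circ\pi$ is homotopic to a smooth map $f:(M',g')\to(\Sigma,h)$ with $\Dil(f)\le1+\varepsilon$. The composition $f\circ\hat\iota$ is homotopic to the identity of $\Sigma$, so it is surjective. By the Gauss-Bonnet theorem,
$$2\pi|\chi(\Sigma)|=\Area(\Sigma,h)\le(1+\varepsilon)\Area_{g'}(\hat\iota)\le(1+\varepsilon)^2\Area_g(\iota).$$
Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\end{document}
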